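\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Area}{Area}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}

\begin{document}
\title[Hardy's exponent for generic domains and surfaces]{Hardy's exponent for almost every convex planar domain and almost every twist surface of revolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hardy conjectured that the remainder in the circle problem is $O(\mu^{1/2+\varepsilon})$. The same bound is expected for every smooth convex planar domain with positive curvature, where Huxley proved $O(\mu^{131/208+\varepsilon})$. In this paper we prove the conjectured bound, for all dilations $\mu$, for almost every such domain. We also show that the remainder in the Weyl formula is $O(\mu^{1/2+\varepsilon})$ for almost every simple surface of revolution satisfying the twist condition.
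\end{abstract}

\subjclass[2020]{Primary 11P21, 35P20; Secondary 11L07}
\keywords{Weyl law, lattice point problem, exponential sum, decoupling.}
\maketitle

\section{Introduction}\label{sec:intro}

Let $g$ be a smooth metric on a closed surface, and let $\mu_1^2\le\mu_2^2\le\cdots$, with $\mu_j\ge0$, be the eigenvalues of its Laplacian. Put
\[
\mathcal N_g(\mu)=\#\{j:\mu_j\le\mu\},\qquad
\mathcal R_g(\mu)=\mathcal N_g(\mu)-\frac{\Area(g)}{4\pi}\mu^2 .
\]
One always has $\mathcal R_g(\mu)=O(\mu)$, and the round sphere attains this order. J.~Duistermaat and V.~Guillemin \cite{DG} improved it to $o(\mu)$ when the closed geodesics form a null set. Finding the true order is much harder. For the square torus it is the Gauss circle problem, where G.~H.~Hardy \cite{Hardy} conjectured the bound $O(\mu^{1/2+\varepsilon})$.

The same exponent is expected for other nondegenerate integrable flows. For Liouville tori see \cite{KMS} and \cite[Remark 1.3.4]{Lap}. For simple surfaces of revolution, Y.~Colin de Verdi\`ere \cite{CdV80} turned the eigenvalue count into a lattice point count and obtained $O(\mu^{2/3})$ in the generic case. P.~Bleher \cite{Bl94} showed, under a twist condition, that $\mu^{-1/2}\mathcal R_g(\mu)$ is almost periodic in the sense of Besicovitch. Thus the exponent $1/2$ holds in mean square.

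Pointwise bounds have stayed far from $1/2$. For the planar disk, J.~Guo, W.~Wang and Z.~Wang \cite{GWW} went below $2/3$. They combined the reduction of \cite{CdV11} with an exponential sum estimate that keeps track of the distance to the singular directions. Huxley's exponent $131/208$ was later reached in \cite{GMWW}. We follow the scheme of \cite{GWW}, with a different estimate for the sums, and reach the conjectured exponent for almost all surfaces of the type considered by Bleher.

For $q\in C^\infty([-1,1])$ with $1+(1-x^2)q(x)>0$, let
\begin{equation}\label{metric}
g_q=\bigl(1+\sin^2u\;q(\cos u)\bigr)^2du^2+\sin^2u\,d\phi^2,\qquad 0\le u\le\pi .
\end{equation}
This is a smooth metric on the sphere. Up to scaling, these are the \emph{simple} surfaces of revolution: those for which the radius of the parallels has just one critical point, a nondegenerate maximum (see \cite[Chapter 4]{Besse}). Define
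\begin{equation}\label{action}
A_q(\nu)=1+\frac1\pi\int_{-1}^1q(x)\,(1-\nu^2-x^2)_+^{1/2}\,dx,\qquad |\nu|\le1 .
\end{equation}
The \emph{twist condition} says that $A_q''$ has no zero in $[-1,1]$. Equivalently, the rotation number of a geodesic has nonzero derivative with respect to its Clairaut constant. Let $\mathcal S$ be the set of $q$ as above that satisfy it. This set is open and contains every nonzero constant $q>-1$.

We say that a property holds for \emph{almost every} element of an open set of smooth functions if the exceptions lie in a countable union of Borel sets, each of which has Lebesgue measure zero in every translate of some finite-dimensional subspace. Such a property is prevalent in the sense of \cite{HSY}. Let $W_N$ be the span of $x^2,x^4,\dots,x^{2N}$.

\begin{theorem}\label{thm:weyl}
Let $n\ge3$, $N\ge n(n+1)$ and $q_0\in C^\infty([-1,1])$. For Lebesgue almost every $q\in(q_0+W_N)\cap\mathcal S$ we have $\mathcal R_{g_q}(\mu)=O(\mu^{1/2+1/n})$. Consequently, for almost every $q\in\mathcal S$,
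\[
\mathcal R_{g_q}(\mu)=O(\mu^{1/2+\varepsilon})\qquad\text{for all }\varepsilon>0 .
\]
\end{theorem}

We now turn to the lattice point problem behind this result. Let $\Omega\subset\R^2$ be a compact convex domain containing the origin in its interior, with smooth boundary of positive curvature. Set
\[
P_\Omega(\mu)=\#(\mu\Omega\cap\Z^2)-\Area(\Omega)\mu^2 .
\]
J.~G.~van der Corput \cite{vdC} proved $P_\Omega(\mu)=O(\mu^{2/3})$, and M.~Huxley \cite{Hux} proved $O(\mu^{131/208+\varepsilon})$. For the circle there are further improvements, see \cite{LY,CGZZ}, but Hardy's conjecture remains open. In the other direction, W.~G.~Nowak \cite{Now} showed that $P_\Omega(\mu)$ is never $o(\mu^{1/2}(\log\mu)^{1/4})$. We refer to \cite{IKKN} for a survey.

The exponent $1/2$ is known for various averages: over translations \cite{Ken}, over $\mu$ \cite{Bl92}, and over ellipses \cite{PT}. These results allow exceptional values of $\mu$ for each domain. Bounds valid for all $\mu$ and almost all rotations are proved in \cite{CdV77,Guo}. They allow the curvature to vanish, and their exponents are $2/3$ or slightly less. To our knowledge, no domain with positive curvature was known to satisfy Hardy's bound.

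We describe $\Omega=\Omega_h$ by its support function $h$, which ranges over the open set
\[
\mathcal C=\{h\in C^\infty(\R/2\pi\Z):\ h>0,\ h+h''>0\}.
\]
For odd $N$, let $V_N$ be the span of $\cos j\phi$ and $\sin j\phi$ with $j$ even and $0\le j<N$. It has dimension $N$.

\begin{theorem}\label{thm:lattice}
Let $n\ge3$, let $N\ge n(n+1)$ be odd, and let $h_0\in C^\infty(\R/2\pi\Z)$. For Lebesgue almost every $h\in(h_0+V_N)\cap\mathcal C$ we have $P_{\Omega_h}(\mu)=O(\mu^{1/2+1/n})$. Consequently, for almost every $h\in\mathcal C$,
\[
P_{\Omega_h}(\mu)=O(\mu^{1/2+\varepsilon})\qquad\text{for all }\varepsilon>0 .
\]
\end{theorem}

By Nowak's theorem, the exponent $1/2$ cannot be lowered.

\begin{remark}
Let $h$ be a random Fourier series, convergent in $C^\infty$, whose coefficients are independent and have densities. By Fubini's theorem, Hardy's bound holds almost surely on the event $h\in\mathcal C$. In particular it holds for some real analytic domains arbitrarily close to the disk. Random power series $q$ can be used in the same way in Theorem \ref{thm:weyl}. The proof does not exhibit an explicit example, and it says nothing about the circle itself.
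\end{remark}

Let us describe the method. After Poisson summation we must bound sums like $\sum_{|k|\asymp K}e(\mu h(k))$ by $K^{3/2}$, for $K\le\mu^{1/2}$. A dyadic range contains about $\mu K$ essentially different values of $\mu$. It is therefore enough to find a moment in $h$, of some order $2s$, that is bounded by $K^{3s}/(\mu K)$. We reduce to primitive vectors $k$, whose directions are $K^{-2}$-separated. The decoupling theorem of J.~Bourgain, C.~Demeter and L.~Guth \cite{BDG} then gives a suitable moment for $K\le\mu^{1/3}$. For larger $K$ we prove an eighth moment estimate, Proposition \ref{prop:mean}(ii).

On a surface of revolution the family of phases degenerates in two directions, those of the meridians and of the equator. As in \cite{GWW}, we decompose according to the distance to these directions and carry that distance through the estimate.

Several other ideas are borrowed. Random curves were used in lattice point problems by Ya.~Sinai \cite{Sin}. Mean values give almost sure bounds, uniform in one parameter, in T.~Wooley's work on Weyl sums \cite{Woo16}. Section \ref{sec:mean} uses the passage from curves to cones of \cite{PS}, the bilinear reduction of \cite{BG}, and an alternating iteration of the kind found in \cite{Woo12,GLYZ}.

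\medskip
{\it Notations:} We write $e(t)=e^{2\pi it}$ and $\psi(t)=t-\lfloor t\rfloor-1/2$. Both $A\lesssim B$ and $A=O(B)$ mean $|A|\le CB$, and $A\asymp B$ means $A\lesssim B\lesssim A$. Constants may depend on $n$, $N$, $\varepsilon$ and the fixed family of domains or surfaces, but not on the size parameters $\mu,R,K,d,\Delta,L,M,X$. The number $\varepsilon>0$ is arbitrary and may change from line to line. The letter $Q$ denotes a closed cube in $\R^N$ with coordinates $\omega=(\omega_0,\dots,\omega_{N-1})$, and $Q_0$ denotes a compact subset of its interior.

\medskip
Section \ref{sec:osc} collects the stationary phase results we need. Section \ref{sec:mean} proves the mean value estimates. Section \ref{sec:grad} transfers them to our families of phases and makes them uniform in $\mu$. Theorem \ref{thm:lattice} and a companion bound for rounding errors are proved in Section \ref{sec:lattice}, and Theorem \ref{thm:weyl} in Section \ref{sec:weyl}.

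\section{Oscillatory Integrals and Dual Phases}\label{sec:osc}

For $h\in\mathcal C$, extend $h$ to $\R^2\setminus\{0\}$ homogeneously of degree one. Extend the radius of curvature $\varrho=h+h''$ homogeneously of degree zero. The following formula is classical, see \cite{Herz}.

\begin{lemma}\label{lem:herz}
With $c=e(3/8)/(2\pi)$, we have for $|\xi|\gtrsim1$
\[
\int_{\Omega_h}e(-x\cdot\xi)\,dx
=\frac{c\,\varrho(\xi)^{1/2}e(-h(\xi))+\bar c\,\varrho(-\xi)^{1/2}e(h(-\xi))}{|\xi|^{3/2}}+O(|\xi|^{-5/2}).
\]
\end{lemma}

For surfaces we need a one-dimensional version with a cutoff at a small scale $\Delta$. Let $f$ be smooth on $[0,1]$ with $f''>0$. Let $\nu(\theta)$ be the inverse function of $f'$, and put
\[
f^*(\theta)=f(\nu(\theta))-\theta\nu(\theta).
\]

\begin{proposition}\label{prop:B}
Let $0<\Delta\le1$. Let $\chi$ be smooth and supported in a subinterval of $(f'(0),f'(1))$ of length $O(\Delta)$, with $\chi^{(j)}\lesssim_j\Delta^{-j}$. If $\mu\Delta^2\gtrsim1$ and $a\ge1$, then
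\begin{multline*}
\sum_{0\le m\le\mu}\chi\bigl(f'(m/\mu)\bigr)e\bigl(a\mu f(m/\mu)\bigr)\\
=e(1/8)\Bigl(\frac\mu a\Bigr)^{1/2}\sum_{b\in\Z}\frac{\chi(b/a)}{f''(\nu(b/a))^{1/2}}\,e\bigl(a\mu f^*(b/a)\bigr)+O\Bigl(\Bigl(\frac\mu a\Bigr)^{1/2}\Bigr).
\end{multline*}
\end{proposition}

\begin{proof}
Extend $f$ to $\R$ with $f''\asymp1$. By Poisson summation the left side equals
\[
\sum_b\mu\int\chi(f'(\nu))\,e\bigl(\mu(af(\nu)-b\nu)\bigr)\,d\nu .
\]
Choose $\theta_0\in\supp\chi$, substitute $\nu=\nu(\theta_0)+\Delta v$, and put $\lambda=a\mu\Delta^2\gtrsim1$. The new amplitude has bounded support and bounded derivatives. Let $C$ be a large constant.

There are $O(1+a\Delta)$ integers with $|b-a\theta_0|\le Ca\Delta$. For these the phase is a constant plus $\lambda\Psi(v)$, where $\Psi$ has bounded derivatives and $\Psi''\asymp1$. Stationary phase gives the stated term, with error $O(\mu\Delta\lambda^{-3/2})$.

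For the other $b$, two integrations by parts give $O(\mu\Delta(\mu\Delta|b-a\theta_0|)^{-2})$. These terms add up to $O(\mu\Delta\lambda^{-2}(1+a\Delta))$. The total error is therefore
\[
\lesssim\mu\Delta\lambda^{-3/2}(1+a\Delta)=(\mu/a)^{1/2}\Bigl(\frac1{a\mu\Delta^2}+\frac1{\mu\Delta}\Bigr)\lesssim(\mu/a)^{1/2}.\qedhere
\]
\end{proof}

We next describe how the dual phases depend on parameters. Let $Z$ be a compact interval. Call a smooth real function $G(z,\omega)$ on $Z\times Q$ \emph{admissible} if
\begin{equation}\label{admissible}
\frac{\partial G}{\partial\omega_l}=u\,y^l\qquad(0\le l<N),
\end{equation}
where $u$ and $y$ are smooth on $Z\times Q$, and neither $u$ nor $\partial_zy$ has a zero.

Consider a family
\begin{equation}\label{family}
f_\omega(\nu)=f_\circ(\nu)+\sum_{l=0}^{N-1}\omega_l(1-\nu^2)^{l+2},\qquad\omega\in Q,
\end{equation}
where $f_\circ$ is a smooth function of $\nu^2$ and $f_\omega''>0$ on $[0,1]$. Then $f_\omega'(0)=0$, and $\theta_1:=f_\omega'(1)$ does not depend on $\omega$. Let $\omega^\circ$ be the center of $Q$.

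\begin{lemma}\label{lem:dual}
There is an admissible function $G$ on $[0,\theta_1^2]\times Q$ such that
\[
f_\omega^*(\theta)=f_{\omega^\circ}^*(\theta)+(\theta_1^2-\theta^2)^2\,G(\theta^2,\omega),\qquad 0\le\theta\le\theta_1 .
\]
\end{lemma}

\begin{proof}
The quantity $z=f_\omega'(\nu)^2$ is a smooth function of $(\nu^2,\omega)$. Its derivative in $\nu^2$ is $f_\omega'(\nu)f_\omega''(\nu)/\nu$, which is positive on $[0,1]$, including at $\nu=0$. Hence $y=1-\nu^2$ is a smooth function of $(z,\omega)$ with $\partial_zy<0$. It vanishes at $z=\theta_1^2$, so $y=(\theta_1^2-z)v$ with $v$ smooth and positive.

Since $f_\omega(\nu)-\theta\nu$ is stationary at $\nu=\nu(\theta)$, we have
\[
\partial_{\omega_l}f_\omega^*(\theta)=y^{l+2}=(\theta_1^2-z)^2v^2y^l,\qquad z=\theta^2 .
\]
Define $G$ by integrating $\sum_lv^2y^l\,d\omega_l$ along the segment from $\omega^\circ$ to $\omega$. The asserted identity follows. Differentiating it gives \eqref{admissible} with $u=v^2$, first for $z<\theta_1^2$ and then everywhere by continuity.
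\end{proof}

\section{Mean Values of Exponential Sums}\label{sec:mean}

Fix a compact interval $Z$ and an integer $N\ge5$. Let $\Pi\cong\R^N$ be the space of real polynomials $x(z)$ of degree less than $N$. A \emph{frequency} is a linear form $\xi$ on $\Pi$, with norm $|\xi|=\max_{j<N}|\xi(z^j)|$. For a finite measure $\fn$ on $\Pi$ put $\widehat\fn(\xi)=\int e(\xi(x))\,d\fn(x)$.

Let $M,X\ge1$. Suppose we are given finitely many points $z_k\in Z$, at mutual distances at least $1/M$, and weights $r_k\asymp1$. For a set $\cA$ of indices put
\[
\xi_k(x)=r_k\,x(z_k),\qquad S_\cA(x)=\sum_{k\in\cA}e(\xi_k(x)).
\]
Let $\fm$ be a probability measure on $\Pi$ such that
\begin{equation}\label{measure}
\widehat\fm\ge0,\qquad\widehat\fm(\xi)\ge\tfrac12\ \text{ for }|\xi|\le1/X,\qquad
\supp\widehat\fm\subset\{|\xi|\lesssim1/X\}.
\end{equation}
We take a dilate by $X$ of one fixed Schwartz density. Write
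\[
D_n=\prod_{i=1}^n\Bigl(1+\frac{M^i}X\Bigr).
\]

\begin{proposition}\label{prop:mean}
Let $\cA$ have $L$ elements.

\textup{(i)} If $1\le n<N$ and $s=n(n+1)/2$, then
\[
\int|S_\cA|^{2s}\,d\fm\lesssim X^\varepsilon L^sD_n .
\]

\textup{(ii)} If $M\lesssim X\le M^2$, then
\[
\int|S_\cA|^8\,d\fm\lesssim X^\varepsilon\,\frac{M^2}X\Bigl(L^4+\frac{LM^4}X\Bigr).
\]
\end{proposition}

We use the decoupling theorem for the moment curve \cite[Theorem 1.2]{BDG} in the following standard form; see also \cite{GLYZ}. The case $n=1$ is Plancherel's theorem.

\begin{theorem}\label{thm:BDG}
Let $p=n(n+1)$ and $C\ge1$. Divide $[0,1]$ into intervals $J$ of length $\sigma$. Suppose that each Schwartz function $F_J$ on $\R^n$ has Fourier support within distance $C\sigma^n$ of the arc $\{(t,t^2,\dots,t^n):t\in J\}$. Then
\[
\Bigl\|\sum_JF_J\Bigr\|_p\lesssim_{n,C,\varepsilon}\sigma^{-\varepsilon}\Bigl(\sum_J\|F_J\|_p^2\Bigr)^{1/2}.
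\]
\end{theorem}

We need a version with a weight. For an interval $\tau\subset Z$, let $t$ be the increasing affine function of $z$ that maps $\tau$ onto $[0,1]$. By a \emph{piece of $\cA$ at scale $\eta$}, where $\eta\in\{1,\frac12,\frac14,\dots\}$, we mean the set of $k\in\cA$ for which $t(z_k)$ lies in a given dyadic interval of length $\eta$. We assign endpoints so that the pieces at each scale partition $\cA$ and the partitions are nested.

\begin{lemma}\label{lem:weighted}
Let $p=n(n+1)$, and let $\fn$ be a finite positive measure on $\Pi$ with $\widehat\fn\ge0$. Suppose that $z_k\in\tau$ for all $k\in\cA$. Let $U$ be a polynomial of degree less than $N-n$ such that $|U(z_k)|\asymp1$ for $k\in\cA$, and
\begin{equation}\label{support}
|\xi(Ut^j)|\lesssim\eta^n\qquad\text{for }\xi\in\supp\widehat\fn,\quad0\le j\le n .
\end{equation}
Then, with $\cB$ running over the pieces of $\cA$ at scale $\eta$,
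\[
\|S_\cA\|_{L^p(\fn)}^2\lesssim\eta^{-\varepsilon}\sum_\cB\|S_\cB\|_{L^p(\fn)}^2 .
\]
\end{lemma}

\begin{proof}
Since $p$ is even, for any set $\cB$ we have
\begin{equation}\label{expand}
\int|S_\cB|^p\,d\fn=\sum\widehat\fn(\xi),\qquad
\xi=\xi_{k_1}+\dots+\xi_{k_{p/2}}-\xi_{k_{p/2+1}}-\dots-\xi_{k_p},
\end{equation}
where the sum is over $\cB^p$. In particular, the norm can only decrease when $\cB$ is replaced by a subset.

Let $\sigma_0$ be the largest power of two not exceeding $\eta^\varepsilon$. Split $\cA$ into $O(\sigma_0^{-n})$ classes, on each of which
\[
r_kU(z_k)=r(1+O(\sigma_0^n))
\]
for some $r$ with $|r|\asymp1$. By the triangle inequality and the remark just made, it suffices to treat one class, at a cost of $\eta^{-O(\varepsilon)}$.

Let $\cB$ be a piece of this class at scale $\ell$, and let $t_0$ be the left endpoint of its dyadic interval. Let $\sigma\in[\sigma_0,1]$ be a power of two with $\sigma\ell\ge\eta$. Put
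\[
P_j=r^{-1}U\cdot\bigl((t-t_0)/\ell\bigr)^j,\qquad1\le j\le n .
\]
For $k\in\cB$ and $t_k=(t(z_k)-t_0)/\ell\in[0,1]$ we have
\begin{equation}\label{nearcurve}
\bigl(\xi_k(P_1),\dots,\xi_k(P_n)\bigr)=(t_k,\dots,t_k^n)+O(\sigma^n).
\end{equation}
By \eqref{support}, every $\xi\in\supp\widehat\fn$ satisfies $|\xi(P_j)|\lesssim\eta^n\ell^{-n}\le\sigma^n$.

Choose a real even Schwartz function $\varphi$ on $\R^n$ with Fourier support in a ball of radius $O(\sigma^n)$ about $0$, such that $\int\varphi^p=1$ and the Fourier transform of $\varphi^p$ lies in $[\frac12,1]$ at all points $(\xi(P_j))_j$ with $\xi\in\supp\widehat\fn$. A suitable dilate of a fixed function has these properties. Expanding as in \eqref{expand}, we get for every $\cB'\subset\cB$
\begin{equation}\label{fibre}
\int|S_{\cB'}|^p\,d\fn\asymp\iint\Bigl|S_{\cB'}\Bigl(x+\sum_jv_jP_j\Bigr)\varphi(v)\Bigr|^p\,dv\,d\fn(x).
\end{equation}
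By \eqref{nearcurve}, Theorem \ref{thm:BDG} applies to the inner integral for each fixed $x$. Minkowski's inequality and \eqref{fibre} then give
\[
\|S_\cB\|_{L^p(\fn)}^2\lesssim\sigma^{-\varepsilon}\sum_{\cB'}\|S_{\cB'}\|_{L^p(\fn)}^2,
\]
where $\cB'$ runs over the pieces of $\cB$ at scale $\sigma\ell$. At most $1+1/\varepsilon$ such steps lead from scale $1$ to scale $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mean}(i)]
We use induction on $n$. The case $n=0$, with $s=0$ and $D_0=1$, is trivial. Apply Lemma \ref{lem:weighted} with $\fn=\fm$, $\tau=Z$, $U=1$ and $\eta\asymp X^{-1/n}$. Each piece $\cB$ has $\#\cB\lesssim1+MX^{-1/n}$. Since $s-n=(n-1)n/2$, the induction hypothesis gives
\[
\int|S_\cB|^{2s}\,d\fm\le(\#\cB)^{2n}\int|S_\cB|^{2(s-n)}\,d\fm
\lesssim X^\varepsilon(\#\cB)^{s+n}D_{n-1}\lesssim X^\varepsilon(\#\cB)^sD_n .
\]
Thus $\|S_\cB\|_{2s}^2\lesssim X^\varepsilon\#\cB\,D_n^{1/s}$. Summing over $\cB$ finishes the proof.
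\end{proof}

Part (ii) rests on the following bilinear estimate. It shows that two further factors cost little if they come from a separated interval.

\begin{lemma}\label{lem:bilinear}
Let $\tau\subset Z$ have length $\delta\ge X^{-1/4}$. Suppose that the points of $\cA_1$ and $\cA_2$ lie in $\tau$, and that the two sets of points are at distance at least $\delta/\Lambda$. Then
\[
\int|S_{\cA_1}|^2|S_{\cA_2}|^6\,d\fm\lesssim_{\Lambda,\varepsilon}X^\varepsilon\,\#\cA_1\,(\#\cA_2)^3\Bigl(1+\frac M{X\delta^3}\Bigr)D_2 .
\]
\end{lemma}

\begin{proof}
Put $Y=X\delta^4\ge1$. Let $b(\eta_1,\eta_2)$ be the least constant such that
\[
\int|S_{\cB_1}|^2|S_{\cB_2}|^6\,d\fm\le b(\eta_1,\eta_2)\,\#\cB_1\,(\#\cB_2)^3
\]
whenever $\cB_i$ is a piece of $\cA_i$ at scale $\eta_i$. We claim that for every $\varepsilon'>0$
\begin{align}
b(\eta,\eta)&\lesssim X^{\varepsilon'}b(\eta^2,\eta)&&\text{if }\eta^2\ge1/Y,\label{step1}\\
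b(\eta^2,\eta)&\lesssim X^{\varepsilon'}b(\eta^2,\eta^2)&&\text{if }\eta^4\ge1/Y.\label{step2}
\end{align}
We will use the following remark. If $P$ is a polynomial in $t$ of degree at most four with bounded coefficients, then its coefficients in $z$ are $O(\delta^{-4})$. Hence
\begin{equation}\label{small}
|\xi'(P)|\lesssim1/Y\qquad\text{for }\xi'\in\supp\widehat\fm .
\end{equation}

To prove \eqref{step1}, fix nonempty pieces $\cB_1,\cB_2$ at scale $\eta$. Take $\fn=|S_{\cB_2}|^6\fm$ and $U=(t-t_2)^2$, where $t_2$ is the value of $t$ at a point of $\cB_2$. Then $\widehat\fn\ge0$, and $|U|\asymp_\Lambda1$ at the points of $\cB_1$. Each $\xi\in\supp\widehat\fn$ is the sum of an element of $\supp\widehat\fm$ and six frequencies $\pm\xi_k$ with $k\in\cB_2$. Therefore
\[
|\xi(Ut^j)|\lesssim1/Y+\eta^2\lesssim\eta^2\qquad(j=0,1)
\]
by \eqref{small}. Lemma \ref{lem:weighted} with $n=1$ splits $\cB_1$ into pieces at scale $\eta^2$. Their cardinalities add up to $\#\cB_1$, and \eqref{step1} follows.

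To prove \eqref{step2}, let $\cB_1$ be at scale $\eta^2$ and $\cB_2$ at scale $\eta$. Take $\fn=|S_{\cB_1}|^2\fm$ and $U=(t-t_1)^2$, where $t_1$ is the value of $t$ at a point of $\cB_1$. Now $|\xi(Ut^j)|\lesssim1/Y+\eta^4\lesssim\eta^4$ for $j=0,1,2$. Lemma \ref{lem:weighted} with $n=2$ splits $\cB_2$ into pieces $\cB$ at scale $\eta^2$, and gives
\[
\int|S_{\cB_2}|^6\,d\fn\lesssim X^{\varepsilon'}\Bigl(\sum_\cB\bigl(b(\eta^2,\eta^2)\,\#\cB_1\bigr)^{1/3}\#\cB\Bigr)^3 .
\]
This is \eqref{step2}.

Fix $j\ge1$ with $2^{-j}\le\varepsilon$. Let $\eta_0$ be the smallest power of two with $\eta_0^{2^j}\ge1/Y$, and put $\eta_*=\eta_0^{2^{j-1}}$. Then $\eta_0^{-1}\lesssim X^\varepsilon$ and $\eta_*^2\asymp_j1/Y$. By the triangle inequality, $b(1,1)\le\eta_0^{-8}b(\eta_0,\eta_0)$. Applying \eqref{step1} and \eqref{step2} alternately, with $\varepsilon'=\varepsilon/j$, we reach
\[
b(1,1)\lesssim X^{O(\varepsilon)}b(\eta_*^2,\eta_*).
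\]
A piece $\cB_1$ at scale $\eta_*^2$ has $O(1+M\delta/Y)$ elements. Bound $|S_{\cB_1}|$ by $\#\cB_1$, and apply Proposition \ref{prop:mean}(i) with $n=2$ to $S_{\cB_2}$. This gives $b(\eta_*^2,\eta_*)\lesssim X^\varepsilon(1+M\delta/Y)D_2$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mean}(ii)]
For an interval $\tau$, let $S_\tau$ be the part of $S_\cA$ with $z_k\in\tau$, and let $L_\tau$ be its number of terms. Divide $\tau$ into $\Lambda$ equal intervals, where $\Lambda$ is a large integer.

For a given $x$, choose among these intervals the one $\tau''$ for which $|S_{\tau''}(x)|$ is largest. Among those at positive distance from $\tau''$, choose the one $\tau'$ for which $|S_{\tau'}(x)|$ is largest. Then $|S_\tau|\le3|S_{\tau''}|+\Lambda|S_{\tau'}|$ and $|S_{\tau'}|\le|S_{\tau''}|$ at $x$. Hence
\[
|S_\tau|^8\le6^8\sum_{\tau''}|S_{\tau''}|^8+(2\Lambda)^8\sum_{\operatorname{dist}(\tau',\tau'')>0}|S_{\tau'}|^2|S_{\tau''}|^6 .
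\]
Start with $\tau=Z$ and iterate on the first sum until the length falls below $X^{-1/4}$. If $\Lambda$ is large in terms of $\varepsilon$, the powers of $6^8$ accumulate to $O(X^\varepsilon)$.

At a length $\delta\ge X^{-1/4}$ we have $M\delta\ge1$, so $L_\tau\lesssim M\delta$. By Lemma \ref{lem:bilinear}, the bilinear terms at this length contribute
\[
\lesssim X^\varepsilon D_2\sum_\tau L_\tau^4\Bigl(1+\frac M{X\delta^3}\Bigr)\lesssim X^\varepsilon D_2\Bigl(L^4+\frac{LM^4}X\Bigr).
\]
There are $O(1+\log X)$ such lengths.

The final intervals have $L_\tau\lesssim MX^{-1/4}$. H\"older's inequality and part (i) with $n=2,3$ give
\[
\int|S_\tau|^8\,d\fm\le\Bigl(\int|S_\tau|^6\,d\fm\Bigr)^{2/3}\Bigl(\int|S_\tau|^{12}\,d\fm\Bigr)^{1/3}\lesssim X^\varepsilon L_\tau^4D_2\,MX^{-1/3}.
\]
Their total is $O(X^\varepsilon D_2LM^4X^{-13/12})$, which is smaller than the previous bound. Finally, $D_2\lesssim M^2/X$ in our range.
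\end{proof}

\section{Nonvanishing Gradients}\label{sec:grad}

In this section $G$ is admissible on $Z\times Q$. The phases need not be linear in $\omega$. The next lemma shows that their moments are nevertheless controlled by those of Section \ref{sec:mean}.

\begin{lemma}\label{lem:transfer}
Let $z_k$, $r_k$, $X$ and $\fm$ be as in Section \ref{sec:mean}, and let $s$ be a positive integer with $2s\le N$. Let $\gamma_k$ be real constants, and let $c_k$ be smooth functions on $Q$ with $D^\alpha c_k\lesssim_\alpha1$ for all $\alpha$. Then
\[
\int_{Q_0}\Bigl|\sum_{k\in\cA}c_k(\omega)\,e\bigl(\gamma_k+Xr_kG(z_k,\omega)\bigr)\Bigr|^{2s}d\omega\lesssim\int|S_\cA|^{2s}\,d\fm .
\]
\end{lemma}

\begin{proof}
Majorize the indicator function of $Q_0$ by a smooth function supported in the interior of $Q$, and expand the power. Each $2s$-tuple of indices gives a frequency $\xi$ as in \eqref{expand}. We regard $\xi$ as a signed measure on $Z$ with at most $N$ atoms. Up to a constant, the phase of the corresponding integral is $X\Phi(\omega)$, where
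\[
\Phi(\omega)=\int G(z,\omega)\,d\xi(z).
\]
Lemma \ref{lem:interp} gives $D^\alpha\Phi\lesssim_\alpha|\xi|$.

For a lower bound on the gradient, fix $\omega$. By \eqref{admissible}, the components of $\nabla\Phi(\omega)$ are the first $N$ moments of the image of the measure $u\,d\xi$ under the diffeomorphism $z\mapsto y(z,\omega)$. Apply Lemma \ref{lem:interp} to this image and to the functions $z^j/u$, expressed in terms of $y$. We obtain
\[
|\xi|\lesssim|\nabla\Phi(\omega)|,
\]
uniformly on $Q$. Integration by parts now bounds the integral by $O((1+X|\xi|)^{-N-1})$.

For any frequency $\zeta$, the number of tuples with $|\xi-\zeta|\le1/X$ is, by \eqref{measure}, at most
\[
2\sum\widehat\fm(\xi-\zeta)=2\int|S_\cA(x)|^{2s}e(-\zeta(x))\,d\fm(x)\le2\int|S_\cA|^{2s}\,d\fm .
\]
Cover the $N$-dimensional space of frequencies by cubes of side $1/X$ and sum.
\end{proof}

We can now prove the estimate used in both applications. There $K$ is the size of a primitive lattice vector, $d$ is its multiple, and $\Delta$ is the distance to a singular direction.

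\begin{proposition}\label{prop:sum}
Let $n\ge3$ and $N\ge n(n+1)$. Let $R,K,d\ge1$ and $0<\Delta\le1$ satisfy
\begin{equation}\label{range}
dK\le R^{1/2}\Delta .
\end{equation}
Let $\cA$ be an index set with $\#\cA\lesssim1+K^2\Delta$. For $k\in\cA$, let $c_k$ and $\varphi_k$ be smooth functions on $Q$, with $\varphi_k$ real and $D^\alpha c_k,D^\alpha\varphi_k\lesssim_\alpha1$ for all $\alpha$. Assume that there are constants $\gamma_k$, weights $r_k\asymp1$ and points $z_k\in Z$ for which one of the following holds:
\begin{enumerate}
\item[\textup{(I)}] $\varphi_k=\gamma_k+r_kG(z_k,\cdot)$, and $|z_k-z_{k'}|\gtrsim\Delta K^{-2}$ for $k\ne k'$;
\item[\textup{(II)}] $\varphi_k=\gamma_k+\Delta^2r_kG(z_k,\cdot)$, and $|z_k-z_{k'}|\gtrsim K^{-2}$ for $k\ne k'$.
\end{enumerate}
Then
\[
\int_{Q_0}\sup_{R/2\le\mu\le4R}\Bigl|\sum_{k\in\cA}c_k(\omega)\,e\bigl(\mu dK\varphi_k(\omega)\bigr)\Bigr|\,d\omega\lesssim K^{3/2}R^{1/(2n)+\varepsilon}.
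\]
\end{proposition}

\begin{proof}
The trivial bound suffices if $K\le R^{1/n}$ or $\Delta\le K^{-1/2}$. Assume that neither holds, and put $T=RdK$. By \eqref{range},
\begin{equation}\label{Tbounds}
K^3\Delta^{-2}\le T\le R^{3/2}\le K^{2n},\qquad L:=\#\cA\lesssim K^2\Delta .
\end{equation}
With a large constant $C$, take
\[
M=CK^2/\Delta,\quad X=T\quad\text{in case (I)},\qquad
M=CK^2,\quad X=T\Delta^2\quad\text{in case (II)}.
\]
In both cases $M\lesssim X\le M^n$.

Let $F(\mu,\omega)$ denote the sum to be estimated. Then $\partial_\mu F=dK\widetilde F$, where $\widetilde F$ is the same sum with amplitudes $2\pi i\varphi_kc_k$. By the fundamental theorem of calculus,
\[
\sup_\mu|F|^{2s}\lesssim dK\int_{R/2}^{4R}\bigl(|F|^{2s}+|\widetilde F|^{2s}\bigr)\,d\mu .
\]
For each $\mu$ apply Lemma \ref{lem:transfer}, with the weights $(\mu/R)r_k$. We get
\[
\int_{Q_0}\sup_\mu|F|^{2s}\,d\omega\lesssim T\,I_s,
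\]
where $I_s$ is the bound for $\int|S_\cA|^{2s}d\fm$ furnished by Proposition \ref{prop:mean}. By H\"older's inequality, it remains to choose $s\le n(n+1)/2$ so that $TI_s\lesssim X^\varepsilon K^{3s}$. We omit the factor $X^\varepsilon$ below.

\smallskip
CASE 1. $X>M^2$. Choose $3\le i\le n$ with $M^{i-1}<X\le M^i$, and put $s=i(i+1)/2$. Then $s\ge2i$ and $D_i\lesssim M^i/X$. By Proposition \ref{prop:mean}(i), $TI_s\lesssim(T/X)L^sM^i$. This is $O(K^{2s+2i}\Delta^{s-i})$ in case (I) and $O(K^{2s+2i}\Delta^{s-2})$ in case (II). Both are $O(K^{3s})$.

\smallskip
CASE 2. $X\le M^2$, and (II) holds. Take $s=4$. Since $X\ge K^3$, Proposition \ref{prop:mean}(ii) gives
\[
TI_4\lesssim\Delta^{-2}\Bigl(L^4M^2+\frac{LM^6}X\Bigr)\lesssim K^{12}\Delta^2+K^{11}\Delta^{-1}\lesssim K^{12}.
\]

\smallskip
CASE 3. $X\le M^2$, and (I) holds. If $\Delta\ge K^{-1/3}$, take $s=4$. By Proposition \ref{prop:mean}(ii) and \eqref{Tbounds},
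\[
TI_4\lesssim L^4M^2+\frac{LM^6}T\lesssim K^{12}\Delta^2+K^{11}\Delta^{-3}\lesssim K^{12}.
\]
If $\Delta<K^{-1/3}$, take $s=6$. Since $D_3\lesssim M^5/X^2$, Proposition \ref{prop:mean}(i) and \eqref{Tbounds} give
\[
TI_6\lesssim\frac{L^6M^5}T\lesssim K^{19}\Delta^3\le K^{18}.\qedhere
\]
\end{proof}

\section{The Two Lattice Point Problems}\label{sec:lattice}

We use one arithmetic fact: the reduced fractions $b/a$ with $K\le a<2K$ are $(2K)^{-2}$-separated. In particular, an interval of length $O(\Delta)$ contains $O(1+K^2\Delta)$ of them.

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
Let $R$ be a large power of two, and put $\kappa=R^{-1/2+1/(2n)}$. Let $\rho\ge0$ be smooth and radial, supported in the unit disk, with integral one. Put $\rho_\kappa=\kappa^{-2}\rho(\cdot/\kappa)$ and
\[
N_\kappa(\mu)=\sum_{k\in\Z^2}(\mathbf 1_{\mu\Omega_h}*\rho_\kappa)(k).
\]
If $\Omega_h$ contains the disk of radius $c_0$ about the origin, convexity gives
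\[
N_\kappa(\mu-\kappa/c_0)\le\#(\mu\Omega_h\cap\Z^2)\le N_\kappa(\mu+\kappa/c_0).
\]
Apply Poisson summation and Lemma \ref{lem:herz}. The error terms of that lemma contribute $O(1)$. So do the terms with $|k|>R^{1/2}$, by the rapid decay of $\widehat\rho$. Hence
\begin{equation}\label{reduction}
\sup_{R\le\mu\le2R}|P_{\Omega_h}(\mu)|\lesssim_hR^{1/2+1/(2n)}+R^{1/2}\Sigma_R(h),
\end{equation}
where
\[
\Sigma_R(h)=\sup_{R/2\le\mu\le4R}\Bigl|\sum_{0<|k|\le R^{1/2}}|k|^{-3/2}\varrho(k)^{1/2}\,\widehat\rho(\kappa k)\,e(\mu h(k))\Bigr|.
\]

Divide the sum into four sectors, obtained from $\{(a,b):|b|\le a\}$ by rotations through right angles. Since $V_N$ is invariant under rotations, it suffices to treat this one sector. Write $k=d(a,b)$ with $\gcd(a,b)=1$, and group the terms according to $d$ and to the power of two $K$ with $K\le a<2K$. Then $dK\le R^{1/2}$.

The space $V_N$ consists of the restrictions to the unit circle of the homogeneous polynomials $\sum_{l<N}\omega_lx_1^{N-1-l}x_2^l$. In these coordinates, with $z=b/a\in[-1,1]$,
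\[
\frac{h(a,b)}K=\frac{h_0(a,b)}K+\frac aK\,G(z,\omega),\qquad
G(z,\omega)=(1+z^2)^{1-N/2}\sum_{l<N}\omega_lz^l .
\]
This $G$ is admissible, with $y=z$. On any cube $Q$ where $h\in\mathcal C$, each group is therefore $d^{-3/2}K^{-3/2}$ times a sum of type (I) in Proposition \ref{prop:sum}, with $\Delta=1$. Sum over $d$ and over the $O(\log R)$ values of $K$. For every compact $\mathcal K\subset(h_0+V_N)\cap\mathcal C$ we obtain
\[
\int_{\mathcal K}\Sigma_R(h)\,dh\lesssim R^{1/(2n)+\varepsilon}.
\]
It follows that $\sum_RR^{-1/n}\Sigma_R(h)$, summed over powers of two, is finite for almost every $h$. With \eqref{reduction}, this proves the first assertion.

The set of $h\in\mathcal C$ for which $P_{\Omega_h}(\mu)\ne O(\mu^{1/2+1/n})$ is Borel. Indeed, the counting function is Borel in $h$ and right continuous in $\mu$, so it is enough to test rational $\mu$. We have shown that this set is null in every translate of $V_N$. Taking the union over $n$ proves the second assertion.
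\end{proof}

The second problem concerns the rounding errors along the curves \eqref{family}. Here the perturbations degenerate at both ends of the curve.

\begin{proposition}\label{prop:rounding}
Let $n\ge3$ and $N\ge n(n+1)$, and let $f_\omega$ be as in \eqref{family}. For almost every $\omega\in Q$ and either sign,
\[
\sum_{0\le m\le\mu}\psi\bigl(\pm\mu f_\omega(m/\mu)+\tfrac12\bigr)=O(\mu^{1/2+1/n}).
\]
\end{proposition}

\begin{proof}
Take a smooth nonnegative partition of unity on $(0,\theta_1)$ with $O(1)$ members for each $\Delta\in\{1,\frac12,\frac14,\dots\}$. We choose it so that a member $\chi$ attached to $\Delta$ satisfies $\chi^{(j)}\lesssim_j\Delta^{-j}$ and is supported in an interval of length $O(\Delta)$ on which either
\[
\text{(I)}\quad\theta\asymp\Delta,\ \ \theta_1-\theta\asymp1,\qquad\text{or}\qquad
\text{(II)}\quad\theta\asymp1,\ \ \theta_1-\theta\asymp\Delta .
\]
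Let $R$ be a large power of two and $R\le\mu\le2R$. Insert the weights $\chi(f_\omega'(m/\mu))$ into the sum. Since $f_\omega''\asymp1$, the endpoints and the members with $\Delta<R^{-1/2}$ involve only $O(R^{1/2})$ values of $m$. We estimate these terms trivially. There remain $O(\log R)$ members.

Fix one of them and put $H=\lfloor R^{1/2}\Delta\rfloor\ge1$. By Vaaler's theorem \cite{Vaa}, $\psi$ lies between two real trigonometric polynomials of degree at most $H$, whose constant terms are $O(1/H)$ and whose $a$-th coefficients are $O(1/|a|)$. Our member involves $O(R\Delta)$ values of $m$, so the constant terms contribute $O(R^{1/2})$.

Apply Proposition \ref{prop:B} to the other terms, using complex conjugation when the frequency is negative. The errors add up to $O(R^{1/2}\sum_aa^{-3/2})=O(R^{1/2})$. Thus the contribution of $\chi$ is bounded by $O(R^{1/2})$ plus a bounded number of expressions
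\begin{equation}\label{dualsum}
R^{1/2}\Bigl|\sum_{1\le a\le H}\sum_{b\in\Z}\frac{\beta_a}{a^{3/2}}\,\frac{\chi(b/a)}{f_\omega''(\nu_\omega(b/a))^{1/2}}\,e\bigl(\mu af_\omega^*(b/a)\bigr)\Bigr|.
\end{equation}
Here $\nu_\omega$ is the inverse of $f_\omega'$, and the numbers $\beta_a=O(1)$ do not depend on $\mu$ or $\omega$.

Replace $(a,b)$ by $d(a,b)$ with $\gcd(a,b)=1$, and group the terms according to $d$ and to $K\le a<2K$. Then \eqref{range} holds, and each group has $O(1+K^2\Delta)$ terms. Put $\theta=b/a$ and $z=\theta^2$. By Lemma \ref{lem:dual}, the phase is $\mu dK\varphi$, where
\[
\varphi(\omega)=\frac aKf_\omega^*(\theta)=\text{const}+\frac aK(\theta_1^2-\theta^2)^2\,G(z,\omega).
\]
For a member of type (I), the factor in front of $G$ is $\asymp1$, and the points $z$ are $\gtrsim\Delta K^{-2}$ apart. For a member of type (II), the factor is $\asymp\Delta^2$, and the points are $\gtrsim K^{-2}$ apart. So each group is $d^{-3/2}K^{-3/2}$ times a sum covered by Proposition \ref{prop:sum}.

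Summing over $d$, $K$ and $\chi$, we find that the supremum over $R\le\mu\le2R$ of the sum of all the expressions \eqref{dualsum} has integral $O(R^{1/2+1/(2n)+\varepsilon})$ over $Q_0$. We conclude by summing over $R$ as in the previous proof, and letting $Q_0$ exhaust the interior of $Q$.
\end{proof}

\section{From Rounding Errors to Eigenvalue Counting}\label{sec:weyl}

Write a simple metric of revolution as $ds^2+r(s)^2d\phi^2$. We quote the Bohr--Sommerfeld theorem of Colin de Verdi\`ere \cite[Section 6]{CdV80}, which is also the starting point of \cite{Bl94}.

\begin{theorem}\label{thm:CdV}
The eigenvalues of a simple surface of revolution, counted with multiplicity, can be labelled by the pairs of integers $(\ell,m)$ with $|m|\le\ell$ so that
\[
\mu_{\ell,m}^2=F(\ell+\tfrac12,m)^2+O(1).
\]
Here $F(p_1,p_2)$ is positive and homogeneous of degree one on $p_1>|p_2|$, and is determined by
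\begin{equation}\label{BS}
\frac1\pi\int\Bigl(F^2-\frac{p_2^2}{r(s)^2}\Bigr)_+^{1/2}ds=p_1-|p_2| .
\end{equation}
\end{theorem}

For the metric \eqref{metric} we have $r=\sin u$ and $ds=(1+r^2q(\cos u))\,du$. The term $1$ in $ds$ gives the action of the round sphere, and in the other term we substitute $x=\cos u$. This yields
\begin{equation}\label{actionformula}
\frac1\pi\int\Bigl(1-\frac{\nu^2}{r^2}\Bigr)_+^{1/2}ds=A_q(\nu)-|\nu|,\qquad|\nu|\le1 .
\end{equation}
With $y=1-\nu^2$, formula \eqref{action} becomes
\begin{equation}\label{Ay}
A_q(\nu)=1+\frac y\pi\int_{-1}^1q(\sqrt y\,v)\sqrt{1-v^2}\,dv .
\end{equation}
Only the even part of $q$ contributes, so $A_q$ is a smooth function of $y\in[0,1]$. Also $A_q(\pm1)=1$.

\begin{lemma}\label{lem:count}
Let $\mathcal N_0(\mu)=\#\{(\ell,m):|m|\le\ell,\ F(\ell+\frac12,m)\le\mu\}$. Then
\[
\mathcal N_0(\mu)=\frac{\Area(g_q)}{4\pi}\mu^2-2\sum_{0\le m\le\mu}\psi\bigl(\mu A_q(m/\mu)+\tfrac12\bigr)+O(1).
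\]
\end{lemma}

\begin{proof}
The left side of \eqref{BS} vanishes for $F\le|p_2|$ and is strictly increasing for $F\ge|p_2|$. By \eqref{actionformula}, the condition $F(\ell+\frac12,m)\le\mu$ therefore means that $|m|\le\mu$ and $\ell+\frac12\le\mu A_q(m/\mu)$. Put $B(\nu)=A_q(\nu)-|\nu|\ge0$. For a given $m$ with $|m|\le\mu$, the number of such $\ell\ge|m|$ is
\[
\bigl\lfloor\mu A_q(m/\mu)+\tfrac12\bigr\rfloor-|m|=\mu B(m/\mu)-\psi\bigl(\mu A_q(m/\mu)+\tfrac12\bigr).
\]
The function $B$ is continuous and piecewise smooth, and it vanishes at $\pm1$. The Euler--Maclaurin formula gives
\[
\sum_{|m|\le\mu}\mu B(m/\mu)=\mu^2\int_{-1}^1B(\nu)\,d\nu+O(1).
\]
By \eqref{actionformula}, the integral equals $\frac12\int r\,ds=\Area(g_q)/(4\pi)$. Since $A_q$ is even, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weyl}]
Theorem \ref{thm:CdV} gives a constant $C=C(q)$ such that, for large $\mu$,
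\[
\mathcal N_0(\mu-C/\mu)\le\mathcal N_{g_q}(\mu)\le\mathcal N_0(\mu+C/\mu).
\]
Such a change of $\mu$ alters the main term by $O(1)$. By Lemma \ref{lem:count}, it suffices to bound the sum of rounding errors.

By \eqref{Ay}, adding $x^{2l+2}$ to $q$ adds a positive multiple of $(1-\nu^2)^{l+2}$ to $A_q$. Near any point of $(q_0+W_N)\cap\mathcal S$ the sign of $A_q''$ is constant. After a linear choice of coordinates on $W_N$, the functions $\pm A_q$ near that point therefore form a family \eqref{family} over a small cube. Countably many such cubes cover $(q_0+W_N)\cap\mathcal S$, so Proposition \ref{prop:rounding} gives the first assertion.

The eigenvalues depend continuously on $q$, by the min-max principle. Hence the set where the bound $O(\mu^{1/2+1/n})$ fails is Borel, as in the proof of Theorem \ref{thm:lattice}. Taking the union over $n$ gives the second assertion.
\end{proof}

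\begin{remark}
The twist condition is used in Proposition \ref{prop:B} and Lemma \ref{lem:dual}. We do not treat surfaces for which $A_q''$ vanishes somewhere, or domains with points of zero curvature.
\end{remark}

\appendix
\section{An Interpolation Lemma}

The following elementary fact is uniform in the positions of the atoms, however close they are.

\begin{lemma}\label{lem:interp}
Let $\xi$ be a real measure with at most $N$ atoms and no other mass, supported in a compact interval $Z\subset[-B,B]$. For every $g\in C^{N-1}(Z)$,
\[
\Bigl|\int g\,d\xi\Bigr|\lesssim_{N,B}\|g\|_{C^{N-1}(Z)}\max_{0\le j<N}\Bigl|\int z^j\,d\xi\Bigr| .
\]
\end{lemma}

\begin{proof}
Let $z_1,\dots,z_J$ be the atoms. At these points $g$ agrees with its Newton polynomial
\[
\sum_{i=1}^Jg[z_1,\dots,z_i]\,(z-z_1)\cdots(z-z_{i-1}).
\]
The divided difference $g[z_1,\dots,z_i]$ is at most $\sup|g^{(i-1)}|$ in absolute value. So this polynomial has degree less than $N$ and coefficients $O_{N,B}(\|g\|_{C^{N-1}})$. Integrating it against $\xi$ gives the bound.
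\end{proof}

\end{document}
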